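\documentclass[11pt,leqno,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=0.95in]{geometry}
\usepackage[colorlinks,linkcolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{assumption}{Assumption}[section]
\newtheorem{remark}{Remark}[section]
\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\Om{\Omega}
\def\al{\alpha}
\def\eps{\varepsilon}
\def\fy{\varphi}
\def\ds{\mathsf d}
\def\m{\mathbf m}
\def\d{\,{\rm d}}
\def\U{\mathcal U}
\def\Z{\mathcal Z}
\def\D{\mathcal D}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Identification of Subdiffusion from One Point Sensor]{One Point Sensor Determines the Order, Diffusivity, Potential and Initial Condition in Subdiffusion on Almost Every Domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
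This paper studies the identification of a subdiffusion model with unknown initial condition from the time trace of the solution at one interior point. On almost every domain in two or three dimensions, we prove that this trace determines the fractional order, a smooth diffusivity whose travel time metric is simple, a smooth potential and the initial condition. Uniqueness holds within the generic class of states whose modes are all visible at the sensor. ``Almost every'' refers to an arbitrarily small random $C^k$ perturbation of a given star-shaped domain, and the good domains also form a residual set. The main step is an inverse spectral theorem in every dimension $d\ge2$: on these domains, one Dirichlet spectrum determines the boundary distance function of a simple metric, and it determines the diffusivity and the potential together. The proof combines heat trace estimates for Brownian loops with a counting argument. An example shows that in the plane the coefficients must be smoother than the boundary.
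\end{abstract}

\maketitle

\section{Introduction}
Let $\Om\subset\R^d$ ($d=2,3$) be a bounded domain, let $T>0$ and $\al\in(0,1]$, and let $U$ solve
\begin{equation}\label{eqn:pde}
\left\{\begin{aligned}
\partial_t^\al U-\nabla\cdot(a(x)\nabla U)+q(x)U&=f(x)&&\text{in }\Om\times(0,T],\\
U&=b(x)&&\text{on }\partial\Om\times(0,T],\\
U(\cdot,0)&=v&&\text{in }\Om.
\end{aligned}\right.
\end{equation}
Here $a>0$ is the diffusivity and $q\ge0$ is the potential. For $\al<1$ the time derivative is that of Djrbashian and Caputo,
\[
\partial_t^\al U(t)=\frac1{\Gamma(1-\al)}\int_0^t(t-s)^{-\al}U'(s)\d s,
\]
and $\partial_t^1=\partial_t$. The model describes transport that is slowed by trapping, for instance in porous media and living cells; see \cite{Jin}.

We ask whether $\al$, $a$, $q$ and $v$ can be recovered from the single observation
\begin{equation}\label{eqn:obs}
U(x_0,t),\qquad t\in\mathcal T,
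\end{equation}
where $x_0\in\Om$ is one point and $\mathcal T\subset(0,T]$ is any set with a positive accumulation point. The measurement is passive: no input is designed, and the initial condition is unknown.

For $a\equiv1$, Wu, Yang and Zhou \cite{WYZ} recovered $q$ and $v$ from two snapshots of $U$ on the whole domain, the second taken sufficiently late. They proved stability and error estimates, and named sparse internal measurements as a problem for future work. For the heat equation, Yamamoto and Zou \cite{YZ} had used one snapshot together with data on a subdomain. In one dimension, time traces at the two end points determine the potential and the initial condition if every mode is excited \cite{SM,JY}; see also \cite{F}. In higher dimensions, Feizmohammadi and Krupchyk \cite{FK} proved generic uniqueness of the potential and the initial data on a known closed manifold. They observe on an open set that satisfies a control condition and contains antipodal points. Cen et al.\ \cite{CJLZ} recovered the order and a polygonal inclusion in the diffusivity from boundary data, with unknown initial condition but with an applied excitation. Very thin observation sets and point sensors have been used to recover sources when the operator is known \cite{LLZ,JZ}.

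When $v$ is unknown, the amplitudes of the modes in \eqref{eqn:obs} are free, and only the eigenvalues carry information on the coefficients. The problem is therefore to determine an elliptic operator from one spectrum. This is impossible on an interval \cite{Borg}. In higher dimensions, the classical positive results rely on hyperbolic dynamics, as in the theorem of Guillemin and Kazhdan \cite{GK}, or on analyticity and symmetry, as in the work of Zelditch \cite{Zel}; see the survey \cite{DH}. Closest to our approach is the theorem of Kurylev, Lassas and Weder \cite{KLW}, who recover an operator from the way its eigenvalues change with a Robin boundary condition; see also \cite{HKLO}. These results need the spectra of a family of boundary conditions. We know of no earlier work that determines a general pair $(a,q)$ in dimension $d\ge2$ from one spectrum or from one passive point sensor.

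In this paper we show that one spectrum is enough on almost every domain. Fix $k\ge2$ and a star-shaped $C^k$ domain, and add to its boundary an arbitrarily $C^k$-small random series of bumps. With probability one, the Dirichlet eigenvalues of $-\nabla\cdot(a\nabla)+q$ on the resulting domain satisfy
\[
\lambda_n(a,q)=\lambda_n(\tilde a,\tilde q)\ \text{ for all }n\quad\Longrightarrow\quad(a,q)=(\tilde a,\tilde q).
\]
This holds simultaneously for all smooth coefficients for which the metrics $a^{-1}{\rm d}x^2$ and $\tilde a^{-1}{\rm d}x^2$ are simple (Theorem~\ref{thm:spec}). The coefficients are not assumed to be known anywhere, and no smallness or symmetry is imposed. The theorem is valid for every $d\ge2$. For anisotropic metrics it gives the boundary distance function, and for Gevrey or analytic coefficients it holds on a residual set of $C^\infty$ domains. It follows that \eqref{eqn:obs} determines
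\[
\al,\quad a,\quad q\quad\text{and}\quad v
\]
within the generic class of states whose modes are all visible at $x_0$ (Theorem~\ref{thm:main}).

The idea is that boundary bumps act as sensors. Two bumps leave an echo in the spectrum. Its delay is twice their distance, and its amplitude involves the integral of the potential along the geodesic between them. An alternating sum over four domains isolates the echo. However, we have only one spectrum, and a competing pair of coefficients may change with the domain. We overcome this by counting. Smooth coefficients have far fewer degrees of freedom than the random boundary. Hence, if uniqueness failed with positive probability, a single pair would be nearly isospectral on four domains that isolate an echo, which is impossible. The comparison of randomness with metric entropy is in the spirit of \cite{SYC}. We also use the Brownian loop measure of \cite{LW}, and the link between Gaussian decay and finite propagation speed from \cite{CS}.

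Section~\ref{sec:pre} describes the domains and reduces the problem to a single geodesic. Section~\ref{sec:heat} computes the response of the spectrum to boundary bumps. Section~\ref{sec:uni} proves the two theorems and examines their hypotheses. Two technical proofs are placed in the Appendix.

We write $(\cdot,\cdot)$ for the $L^2(\Om)$ inner product and $\Sp$ for the unit sphere of $\R^d$. A coefficient is called smooth, or Gevrey, if it has that regularity on a neighborhood of $\overline\Om$; the Gevrey order is arbitrary. The positive constants $c$ and $C$ may change from line to line. Statements about spectra are made for all $d\ge2$, and statements about \eqref{eqn:pde} for $d=2,3$.

\section{Setting and reduction of the inverse problem}\label{sec:pre}

\subsection{Preliminary}
For $2\le k\le\infty$, let $\mathcal R^k$ be the set of positive functions in $C^k(\Sp)$. To $r\in\mathcal R^k$ we associate the domain
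\[
\Om_r=\{\varrho\omega:\ \omega\in\Sp,\ 0\le\varrho<r(\omega)\}.
\]
Up to translation, every bounded convex $C^k$ domain has this form. Fix a smooth function $0\le\beta\le1$, compactly supported in the open unit ball, with $\beta(x)=1$ for $|x|\le\frac12$. Let $h_j=2^{-j}$, and let $Z_j$ be a maximal $4h_j$-separated subset of $\Sp$. For finite $k$, a base function $r_{\rm b}\in\mathcal R^k$ and $j_0\ge1$, put
\begin{equation}\label{eqn:random}
r_\xi(\omega)=r_{\rm b}(\omega)+\sum_{j\ge j_0}\sum_{z\in Z_j}\xi_{j,z}\,h_j^{k+1}\beta\Big(\frac{\omega-z}{h_j}\Big),
\end{equation}
where the $\xi_{j,z}\in\{0,1\}$ are independent fair coins. Bumps of the same level have disjoint supports, so $\|r_\xi-r_{\rm b}\|_{C^k}\le C2^{-j_0}$.

A set closed in the $C^1$ topology is called \emph{null} if it contains $r_\xi$ with probability zero for every $r_{\rm b}$ and $j_0$. A subset of $\mathcal R^k$ is \emph{negligible} if it lies in a countable union of null sets. A null set has empty interior in $\mathcal R^k$, so a negligible set is also meager.

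A compact Riemannian manifold is simple if it is simply connected and has a smooth strictly convex boundary and no conjugate points. We say that a smooth metric $g$ is \emph{simple on $\Om$} if $\partial\Om$ has positive definite second fundamental form for $g$, and $\overline\Om$ lies in the interior of a simple manifold $(M_1,g)$ with $M_1\subset\R^d$. Two distinct boundary points are then joined by a unique geodesic in $M_1$, which we call a \emph{chord}. It is minimizing, its interior lies in $\Om$, and it is transversal to $\partial\Om$. Its length is denoted by $\ds_g$. For example, $a^{-1}{\rm d}x^2$ is simple on a domain with positively curved boundary if $a$ is $C^2$-close to a positive constant.

For a metric $g$ and a real potential $V$, let $A$ be the Dirichlet realization of $-\Delta_g+V$ on $\Om$, with eigenvalues $\lambda_1\le\lambda_2\le\cdots$. Objects belonging to a second set of coefficients carry a tilde. We call $A$ and $\tilde A$ \emph{almost isospectral} if
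\begin{equation}\label{eqn:nu}
\nu=\sum_n\delta_{\lambda_n}-\sum_n\delta_{\tilde\lambda_n}
\end{equation}
is a finite sum of signed unit masses. Multiplication by $a^{d/4}$ conjugates $-\nabla\cdot(a\nabla)+q$ unitarily to $A$, with
\begin{equation}\label{eqn:liou}
g=a^{-1}{\rm d}x^2,\qquad V=q+a^{-d/4}\Delta_g a^{d/4}.
\end{equation}

\begin{assumption}\label{ass:data}
The coefficients $a>0$ and $q\ge0$ are smooth, and $a^{-1}{\rm d}x^2$ is simple on $\Om$. Moreover, $\al\in(0,1]$, $v,f\in L^2(\Om)$, and $b$ is the trace of a function in $H^2(\Om)$.
\end{assumption}

Let $w\in H^2(\Om)$ be the stationary solution of \eqref{eqn:pde}, and let $\fy_n$ be orthonormal Dirichlet eigenfunctions of $-\nabla\cdot(a\nabla)+q$. With the Mittag--Leffler function $E_{\al,1}$, the solution formula \cite{Jin,SY} gives
\begin{equation}\label{eqn:rep}
U(x_0,t)=w(x_0)+\sum_n c_nE_{\al,1}(-\lambda_nt^\al),\qquad c_n=(v-w,\fy_n)\,\fy_n(x_0).
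\end{equation}
We call the data \emph{visible at $x_0$} if all eigenvalues are simple and all $c_n$ are nonzero.

\begin{lemma}\label{lem:trace}
Suppose that two sets of data satisfy Assumption~\ref{ass:data} and give the same observation \eqref{eqn:obs}, and that the first is visible at $x_0$. Then $\al=\tilde\al$, and
\[
\sum_{\lambda_n=\lambda}c_n=\sum_{\tilde\lambda_n=\lambda}\tilde c_n\qquad\text{for every }\lambda>0.
\]
\end{lemma}
\begin{proof}
Since $d\le3$, evaluation at $x_0$ is bounded on $H^2(\Om)\cap H_0^1(\Om)$. Hence $\sum\lambda_n^{-2}\fy_n(x_0)^2<\infty$ and $\sum|c_n|/\lambda_n<\infty$. In a sector around the positive $t$ axis we have $|E_{\al,1}(-\lambda t^\al)|\le C(1+\lambda|t|^\al)^{-1}$. Thus \eqref{eqn:rep} is analytic for $t>0$, and the two series agree for all $t>0$. As $E_{\al,1}$ is positive on the negative axis, we may take Laplace transforms term by term. This gives $\Phi(z^\al)=\tilde\Phi(z^{\tilde\al})$ for $z>0$, where
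\[
\Phi(z)=w(x_0)+\sum_n\frac{c_nz}{z+\lambda_n}
\]
is meromorphic in $\mathbb C$. Therefore $\Phi(e^{\al s})=\tilde\Phi(e^{\tilde\al s})$ for all $s\in\mathbb C$. The left side has poles, and the least positive imaginary part of a pole is $\pi/\al$. For the right side this number is $\pi/\tilde\al$. So $\al=\tilde\al$ and $\Phi=\tilde\Phi$, and it remains to compare residues.
\end{proof}

The next lemma is known. Part (i) is due to Mukhometov \cite{Muk}. We include the argument of Croke \cite{Croke}, because $\partial\Om$ has only finite smoothness.

\begin{lemma}\label{lem:rigid}
Let $g$ and $\tilde g$ be simple on $\Om$.
\begin{itemize}
\item[(i)] If they are conformal and $\ds_g=\ds_{\tilde g}$ on $\partial\Om\times\partial\Om$, then $g=\tilde g$ in $\Om$.
\item[(ii)] If $p\in C(\overline\Om)$ integrates to zero over every chord of $g$, then $p=0$.
\end{itemize}
\end{lemma}
\begin{proof}
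Write $\tilde g=\phi^2g$. The $\tilde g$-length of a chord of $g$ is at least its $g$-length. Santal\'o's formula on $M_1$, applied to $(\phi-1)1_\Om$, gives $\int_\Om(\phi-1)\d\!\vol_g\ge0$. Exchanging the metrics gives $\int_\Om(\phi^{-1}-1)\phi^d\d\!\vol_g\ge0$. The sum is $\int_\Om(\phi-1)(1-\phi^{d-1})\d\!\vol_g\ge0$, which forces $\phi=1$.

The geodesic X-ray transform of a simple manifold is injective on $L^2$ functions supported in its interior \cite{SU}. Applied to $p1_\Om$, this proves (ii).
\end{proof}

\subsection{Reduction to one chord}
Let $B$ be a ball centered at the origin. A \emph{system} is a quadruple $P=(g,V,\tilde g,\tilde V)$ of smooth metrics and smooth nonnegative potentials on $\R^d$, such that the metrics are Euclidean and the potentials vanish outside $B$. For a system, $\ds_g$ denotes the distance in $(\R^d,g)$.

Let $r\in\mathcal R^2$ with $\overline\Om_r\subset B$. We call $(r,P)$ \emph{separated} if there are distinct points $y,y'\in\partial\Om_r$ with the following properties. They are joined by exactly one $g$-minimizing geodesic $\sigma:[0,1]\to\R^d$. Its interior lies in $\Om_r$, and at each end it is neither tangent nor normal to $\partial\Om_r$. Finally, one of the following holds:
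\begin{itemize}
\item[(A)] $\ds_g(y,y')<\ds_{\tilde g}(y,y')$;
\item[(B)] $g=\tilde g$ on $\R^d$, and $\bar p:=\int_0^1(\tilde V-V)(\sigma(s))\d s\ne0$.
\end{itemize}

\begin{lemma}\label{lem:sep}
Let $g,\tilde g$ be simple on $\Om_r$ and let $V,\tilde V$ be smooth. Suppose that the boundary distance functions differ, or that $g=\tilde g$ and $V\not\equiv\tilde V$ in $\Om_r$. After possibly exchanging the two pairs and adding a common constant to the potentials, the coefficients extend from $\overline\Om_r$ to a system $P$ such that $(r,P)$ is separated. Gevrey coefficients have Gevrey extensions.
\end{lemma}
\begin{proof}
Make the potentials positive and extend all coefficients by cutoff functions, leaving them unchanged on a small neighborhood $\Om_1\subset M_1$ of $\overline\Om_r$. Multiply each metric by a factor that is at least one, equals one near $\overline\Om_r$ and outside $B$, and is very large on a shell around $\overline\Om_r$ inside $\Om_1$. A curve from $\overline\Om_r$ that leaves $\Om_1$ is then longer than every chord. Hence chords are the unique minimizers in $\R^d$. If $g=\tilde g$ in $\Om_r$, we use the same extension for both. All cutoffs can be taken Gevrey.

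By hypothesis and Lemma~\ref{lem:rigid}(ii), the inequality in (A) or (B) holds on a nonempty open set of pairs $(y,y')$. For each $y$, exactly one chord is normal at $y$, and it depends continuously on $y$. So the pairs whose chord is normal at one of its ends form a nowhere dense set, which we avoid.
\end{proof}

From now until Lemma~\ref{lem:null}, we fix a separated pair $(r^0,P^0)$, together with $y$, $y'$, $\sigma$ and, in case (B), $\bar p$. Let $\U_\eps$ consist of all $(r,P)$ with
\[
\|r-r^0\|_{C^1}<\eps,\qquad\|P-P^0\|_{C^2}<\eps,
\]
where in case (B) we also require $g=\tilde g$. A pair of points $(x,x')$ is \emph{near the ends} if $|x-y|<3\eps$ and $|x'-y'|<3\eps$.

In case (B), let $\sigma^*:\R/\mathbb Z\to\R^d$ run along $\sigma$ and back at constant speed, with $\sigma^*(0)=y$. By continuity we can fix $\eps_1>0$ such that, for all small $\eps$ and all $(r,P)\in\U_\eps$, continuous loops $\gamma$ satisfy
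\begin{equation}\label{eqn:avg}
\sup|\gamma-\sigma^*|\le2\eps_1\quad\Longrightarrow\quad\Big|\int_0^1(\tilde V-V)(\gamma(s))\d s-\bar p\Big|\le\frac{|\bar p|}2.
\end{equation}

\begin{lemma}\label{lem:geom}
There are $\eps,c_0,s_0>0$ and regular curves $\omega,\omega':[0,s_0]\to\Sp$, starting at $y/|y|$ and $y'/|y'|$, such that the following holds for all $(r,P)\in\U_\eps$ and all $(x,x')$ near the ends, with $L=\ds_g(x,x')$.
\begin{itemize}
\item[(i)] The function $\ds_g\big(r(\omega(s))\omega(s),\,r(\omega'(s'))\omega'(s')\big)$ increases at a rate of at least $c_0$ in each of $s,s'\in[0,s_0]$.
\item[(ii)] Let $x,x'\in\Om_r$ have distance at least $\rho$ from $\partial\Om_r$. A minimizing geodesic from $x$ to $x'$ lies in $\Om_r$, and at arc length $\ell$ its $g$-distance from $\partial\Om_r$ is at least $c_0(\rho+\min(\ell,L-\ell))$.
\item[(iii)] We have $L\ge c_0$. In case (A), every pair near the ends has $\tilde g$-distance at least $L+c_0$.
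\item[(iv)] In case (B), let $\gamma\in H^1(\R/\mathbb Z;\R^d)$ satisfy $\int_0^1|\dot\gamma|_g^2\le4L^2+c_0$, and let $(\gamma(0),\gamma(s))$ be near the ends for some $s$. Then $\sup|\gamma-\sigma^*|\le\eps_1$.
\end{itemize}
\end{lemma}
\begin{proof}
As $\eps\to0$, all $g$-minimizing geodesics between pairs near the ends converge to $\sigma$ in $C^1[0,1]$. Indeed, the geodesic equation makes them precompact in $C^1$, and every limit is a $g^0$-minimizer from $y$ to $y'$.

Since $\sigma$ is not normal, $\partial\Om_{r^0}$ has tangent vectors $e$ at $y$ and $e'$ at $y'$ with $\langle e,\dot\sigma(0)\rangle_{g^0}<0<\langle e',\dot\sigma(1)\rangle_{g^0}$. Choose $\omega,\omega'$ so that the corresponding curves on $\partial\Om_{r^0}$ have these initial velocities. The function in (i) is Lipschitz. By the first variation formula and the convergence above, each partial derivative is at least $c_0$ wherever it exists, provided $\eps$ and then $s_0$ are small. This proves (i).

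Near the boundary, the $C^1$ function $r(x/|x|)-|x|$ is comparable to the signed distance to $\partial\Om_r$. By transversality, its derivative along the geodesic is at least $c$ on a fixed initial interval and at most $-c$ on a fixed final interval. The rest of the geodesic stays in a fixed compact subset of $\Om_r$. This proves (ii). Part (iii) follows by continuity.

If (iv) failed for arbitrarily small $\eps$ and $c_0$, a sequence of counterexamples would converge uniformly and weakly in $H^1$. The limit would start at $y$, pass through $y'$ and have $g^0$-energy at most $4\ds_{g^0}(y,y')^2$. Such a loop has constant speed and consists of two minimizing arcs. Hence it equals $\sigma^*$, a contradiction.
\end{proof}

We fix this $\eps$, small enough that $\overline\Om_r\subset B$ throughout $\U_\eps$. In the next section, all constants and exponents depend only on $d$, $k$ and $\U_\eps$. In particular, they do not depend on derivatives of $P$ of order higher than two.

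\section{Response of the spectrum to boundary bumps}\label{sec:heat}

\subsection{Estimates for Brownian loops}
Let $(r,P)\in\U_\eps$. Let $X$ be the diffusion generated by $\Delta_g$ on $\R^d$, $p_t$ its heat kernel, and $p_t^{\Om}$ the Dirichlet heat kernel on $\Om$. We use two standard bounds:
\begin{align}
p_t(x,x')&\le Ct^{-d}e^{-\ds_g(x,x')^2/4t},&&x,x'\in B,\quad0<t\le1,\label{eqn:gauss}\\
\mathbb P_x\Big(\sup_{s\le t}|X_s-x|\ge\varrho\Big)&\le Ce^{-c\varrho^2/t},&&0<\varrho\le1,\quad t>0.\label{eqn:exit}
\end{align}
The first follows from $p_t\le Ct^{-d/2}(1+\ds_g^2/t)^{d/2}e^{-\ds_g^2/4t}$, which holds under a Euclidean Faber--Krahn inequality \cite[Chapter 15]{Grig}. Its constant therefore depends only on ellipticity. The second is the exponential martingale inequality for a diffusion with bounded coefficients.

Let $\mathbb P^t_{x,x}$ be the law of the bridge of duration $t$ from $x$ to $x$. The loop measure
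\[
\m_t=\int p_t(x,x)\,\mathbb P^t_{x,x}\d\!\vol_g(x)
\]
lives on loops $\gamma:\R/t\mathbb Z\to\R^d$ and is invariant under rotations of time. The joint density of finitely many positions is the cyclic product of heat kernels. We restrict $\m_t$ to loops contained in $B$. The Feynman--Kac formula on $\Om=\Om_r$ reads
\begin{equation}\label{eqn:FK}
\Tr e^{-tA}=\int1_{\{\gamma\subset\Om\}}\exp\Big(-\int_0^tV(\gamma(s))\d s\Big)\d\m_t(\gamma).
\end{equation}

\begin{lemma}\label{lem:upper}
Let $E,E'\subset B$ be $\sigma$-compact, and let $t>0$ be small.
\begin{itemize}
\item[(i)] If $\ds_g(E,E')\ge L$, the loops that meet both sets have measure at most $t^{-C}e^{-L^2/t}$. The same holds for $\tilde g$ and its loop measure.
\item[(ii)] In case (B), suppose that $E$ and $E'$ lie within $2\eps$ of $y$ and $y'$ respectively. Let $L$ be the $g$-distance of some pair near the ends. Outside a set of measure at most $t^{-C}e^{-(L^2+c)/t}$, every loop that meets both sets satisfies
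\[
\Big|\frac1t\int_0^t(\tilde V-V)(\gamma(s))\d s-\bar p\Big|\le\frac{|\bar p|}2.
\]
\end{itemize}
\end{lemma}
\begin{proof}
Divide $\R/t\mathbb Z$ into $n=\lceil t^{-3}\rceil$ equal cells, whose length lies between $t^4/2$ and $t^4$. Call a loop tame if on each cell it stays within distance $t$ of its position at the start of that cell. By rotation invariance, the Markov property, \eqref{eqn:gauss} and \eqref{eqn:exit}, the other loops have measure at most $t^{-C}e^{-c/t^2}$. This can be absorbed in both estimates.

If $L\le Ct$, part (i) follows from the bound on the total mass. Otherwise, a tame loop that meets both sets is within $t$ of $E$ and of $E'$ at two distinct grid times $s_1,s_2$. Let $u$ and $t-u$ be the durations of the two arcs between them. Since $u^{-1}+(t-u)^{-1}\ge4/t$, the joint density of the two positions is at most $t^{-C}e^{-(L-Ct)^2/t}$. Integrating over $B\times B$ and summing over at most $n^2$ pairs of times proves (i).

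For (ii), take $s_1,s_2$ as above and any grid time $s$. Join the positions at these two or three times by minimizing geodesics, and rescale time so that $s_1$ becomes $0$ and the period becomes $1$. If $S$ is the energy of the resulting loop, then \eqref{eqn:gauss} bounds the joint density by $t^{-C}e^{-S/4t}$. Suppose that
\[
|\gamma(s)-\sigma^*((s-s_1)/t)|>\eps_1.
\]
Then $S>4L^2+c_0$ by Lemma~\ref{lem:geom}(iv). Summing over at most $n^3$ triples of times, we see that these loops form an exceptional set of the stated size. The remaining tame loops, after rescaling, are uniformly within $2\eps_1$ of $\sigma^*$. Now \eqref{eqn:avg} applies.
\end{proof}

The next two lemmas are proved in the Appendix. The first is a lower bound with the same Gaussian exponent as \eqref{eqn:gauss}. The second converts Gaussian decay of a heat trace into finite propagation speed.

\begin{lemma}\label{lem:lower}
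Let $x,x'\in\Om_r$ be near the ends and at distance at least $\rho$ from $\partial\Om_r$. If $0<\rho\le t$ and $t$ is small, then
\[
p^{\Om_r}_{t/2}(x,x')\ge\rho^C e^{-\ds_g(x,x')^2/2t}.
\]
\end{lemma}

\begin{lemma}\label{lem:speed}
Let $\mu$ be a signed Radon measure on $[0,\infty)$ whose total variation grows at most polynomially. Suppose that $|\int e^{-t\lambda}\d\mu(\lambda)|\le t^{-C}e^{-L^2/t}$ for all small $t>0$. Then for every $\psi\in C_c^\infty((-\infty,4L^2))$,
\[
\int\Big(\int_\R\psi(s^2)\cos(s\sqrt\lambda)\d s\Big)\d\mu(\lambda)=0.
\]
\end{lemma}

\subsection{An estimate on four domains}
Fix a finite $k\ge2$. Let $h=h_j$ be small and put $M=\lfloor h^{-1/3}\rfloor$. For $1\le l\le M$, choose $z_l,z_l'\in Z_j$ within $4h$ of $\omega(lh^{1/2})$ and $\omega'(lh^{1/2})$ respectively. These $2M$ points are distinct. Given a radial function $r^*$ and binary words $\eta,\eta'\in\{0,1\}^M$, define
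\begin{equation}\label{eqn:words}
r_{\eta,\eta'}=r^*+h^{k+1}\sum_{l=1}^M\Big(\eta_l\,\beta\Big(\frac{\cdot-z_l}h\Big)+\eta_l'\,\beta\Big(\frac{\cdot-z_l'}h\Big)\Big).
\end{equation}

To compare spectra, we use the class $\mathcal F_h$ of functions $F\in C^1[0,\infty)$ with
\[
|F(\lambda)|+|F'(\lambda)|\le(1+h\sqrt\lambda)^{-d-3}.
\]
For a finite signed measure $\nu$ on $[0,\infty)$, and with $A,\tilde A$ the operators of $P$ on $\Om_r$, set
\[
\D_h(r;P,\nu)=\sup_{F\in\mathcal F_h}\Big|\Tr F(A)-\Tr F(\tilde A)-\int F\d\nu\Big|.
\]
This quantity vanishes when \eqref{eqn:nu} holds.

\begin{lemma}\label{lem:four}
There is $\Lambda>0$ such that the following holds for all small $h$. Suppose that $(r_{\eta,\eta'},P)\in\U_\eps$ for all words $\eta,\eta'$. Then for every $\nu$, the set
\[
\{(\eta,\eta'):\ \D_h(r_{\eta,\eta'};P,\nu)<h^\Lambda\}
\]
contains no rectangle $\{\eta,\zeta\}\times\{\eta',\zeta'\}$ with $\eta\ne\zeta$ and $\eta'\ne\zeta'$.
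\end{lemma}
\begin{proof}
Fix a rectangle. For a quantity $Q$ that depends on the two words, write
\[
\Box Q=Q(\eta,\eta')-Q(\zeta,\eta')-Q(\eta,\zeta')+Q(\zeta,\zeta').
\]
Let $i$ be the first index at which $\eta$ and $\zeta$ differ, and $m$ the first at which $\eta'$ and $\zeta'$ differ. After relabeling, $\eta_i=\eta'_m=1$. Let $D$ be the domain of the words $(\eta,\eta')$.

\smallskip\noindent\emph{Step 1: the loops that contribute.}
The $l$th bump of the first word adds to $\Om_{r^*}$ the set
\[
E_l=\{\varrho\theta:\ \theta\in\Sp,\ r^*(\theta)\le\varrho<r^*(\theta)+h^{k+1}\beta((\theta-z_l)/h)\},
\]
which lies within $Ch$ of $y_l=r^*(z_l)z_l$. Define $E'_l$ and $y_l'$ in the same way. These $2M$ sets are disjoint. For small $h$, they lie within $2\eps$ of $y$ and $y'$ respectively. Put $L=\ds_g(y_i,y'_m)$. Call $(l,l')$ a later pair if $l\ge i$, $l'\ge m$ and $(l,l')\ne(i,m)$. By Lemma~\ref{lem:geom}(i),
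\begin{equation}\label{eqn:gap}
\ds_g(E_i,E'_m)\ge L-Ch,\qquad\ds_g(E_l,E'_{l'})\ge L+ch^{1/2}\quad\text{for later pairs}.
\end{equation}

Let $I_\eta(\gamma)$ be the indicator that $\gamma$ avoids every $E_l$ with $\eta_l=0$, and define $I'_{\eta'}$ likewise. Let $D_{\max}$ be the domain with all $2M$ bumps present. A loop lies in the domain of $(\eta,\eta')$ exactly when it lies in $D_{\max}$ and $I_\eta I'_{\eta'}=1$. Hence \eqref{eqn:FK} gives
\begin{equation}\label{eqn:box}
\Box\Tr e^{-tA}=\int\chi\,e^{-\int_0^tV(\gamma)}\d\m_t,\qquad
\chi=1_{\{\gamma\subset D_{\max}\}}(I_\eta-I_\zeta)(I'_{\eta'}-I'_{\zeta'}).
\end{equation}
The same formula holds for $\tilde A$, with its own potential and loop measure. If $\chi(\gamma)\ne0$, then $\gamma$ meets some $E_l$ with $l\ge i$ and some $E'_{l'}$ with $l'\ge m$. Lemmas~\ref{lem:upper}(i) and~\ref{lem:geom}(iii) therefore yield, for all small $t$,
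\begin{equation}\label{eqn:decay}
|\Box\Tr e^{-tA}|+|\Box\Tr e^{-t\tilde A}|\le t^{-C}e^{-(L-C_1h)^2/t}.
\end{equation}

\smallskip\noindent\emph{Step 2: a lower bound at $t=h$.}
Let $\mathcal L$ be the set of loops in $D$ that meet both $E_i$ and $E'_m$. If a loop does not meet both sets of any later pair, then $\chi=1_{\mathcal L}$ on it. Indeed, either both sides vanish, or the loop meets $E_i$ and $E'_m$, in which case $I_\zeta=I'_{\zeta'}=0$. There are at most $M^2$ later pairs, so \eqref{eqn:gap} and Lemma~\ref{lem:upper}(i) give
\begin{equation}\label{eqn:later}
\int|\chi-1_{\mathcal L}|\d\m_h\le h^{-C}e^{-L^2/h}e^{-ch^{-1/2}}.
\end{equation}
Since $r^*$ is uniformly Lipschitz, $E_i$ and $E'_m$ contain balls of radius $2\rho$ with $\rho=ch^{k+1}$. Let $K$ and $K'$ be the concentric balls of radius $\rho$. A loop in $D$ with $\gamma(0)\in K$ and $\gamma(h/2)\in K'$ belongs to $\mathcal L$. We have $\ds_g\le L+Ch$ on $K\times K'$, so Lemma~\ref{lem:lower} gives
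\begin{equation}\label{eqn:mass}
\m_h(\mathcal L)\ge\int_K\int_{K'}p^D_{h/2}(x,x')^2\d\!\vol_g(x')\d\!\vol_g(x)\ge h^Ce^{-L^2/h}.
\end{equation}

In case (A), the contribution of $\mathcal L$ to \eqref{eqn:box} is at least $\m_h(\mathcal L)/2$. On the other hand, $|\Box\Tr e^{-h\tilde A}|\le h^{-C}e^{-(L+c_0)^2/h}$ by Lemmas~\ref{lem:geom}(iii) and~\ref{lem:upper}(i).

In case (B), the two loop measures coincide, and
\[
e^{-\int_0^hV(\gamma)}-e^{-\int_0^h\tilde V(\gamma)}=\int_0^h(\tilde V-V)(\gamma(s))\d s+O(h^2).
\]
By Lemma~\ref{lem:upper}(ii), this difference has the sign of $\bar p$ and modulus at least $h|\bar p|/4$ on $\mathcal L$, apart from a set of measure at most $h^{-C}e^{-(L^2+c)/h}$.

In both cases, the errors, including \eqref{eqn:later}, are smaller than \eqref{eqn:mass} by more than any power of $h$. Thus
\begin{equation}\label{eqn:signal}
e^{L^2/h}\big|\Box(\Tr e^{-hA}-\Tr e^{-h\tilde A})\big|\ge h^C.
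\end{equation}

\smallskip\noindent\emph{Step 3: removal of the exponential factor.}
Choose $C_2$ with $4(L-C_1h)^2\ge4L^2-C_2h$. Let $\vartheta$ be a fixed smooth function equal to $0$ on $(-\infty,-C_2-2]$ and to $1$ on $[-C_2-1,\infty)$. With $u=(s^2-4L^2)/h$, put
\[
\phi(s)=(4\pi h)^{-1/2}\vartheta(u)e^{-u/4},\qquad F(\lambda)=\int_\R\phi(s)\cos(s\sqrt\lambda)\d s.
\]
Without the factor $\vartheta$, this integral would equal $e^{L^2/h}e^{-h\lambda}$. Hence $e^{L^2/h}e^{-h\lambda}-F(\lambda)$ is the cosine transform of a function $\psi(s^2)$, where $\psi\in C_c^\infty(\R)$ is supported in $(-\infty,4(L-C_1h)^2)$. By \eqref{eqn:decay}, Lemma~\ref{lem:speed} applies to $\Box\sum\delta_{\lambda_n}$ and to $\Box\sum\delta_{\tilde\lambda_n}$. Consequently,
\[
\Box(\Tr F(A)-\Tr F(\tilde A))=e^{L^2/h}\,\Box(\Tr e^{-hA}-\Tr e^{-h\tilde A}).
\]
The function $\vartheta(u)e^{-u/4}$ is a fixed Schwartz function, and $c\le L\le C$. Changing variables from $s$ to $u$ gives
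\[
\|\partial_s^l(s^n\phi)\|_{L^1}\le Ch^{1/2-l},\qquad0\le l\le d+3,\quad0\le n\le2.
\]
Integration by parts then yields $|F|+|F'|\le Ch^{1/2}(1+h\sqrt\lambda)^{-d-3}$. So $F\in\mathcal F_h$ for small $h$. Finally, $\Box\int F\d\nu=0$. By \eqref{eqn:signal}, one of the four domains has $\D_h\ge h^C/4$, which proves the lemma.
\end{proof}

\section{Uniqueness of the inverse problem}\label{sec:uni}

\subsection{Determination of the coefficients from one spectrum}
For $N,R\in\mathbb N$, let $\mathcal M_R$ be the set of sums of at most $R$ signed unit masses in $[0,R]$. Consider all $r$ for which there is a system $P$ such that
\[
(r,P)\in\U_{\eps/2},\qquad\|P\|_{C^N}\le R,\qquad\text{the measure \eqref{eqn:nu} belongs to }\mathcal M_R.
\]
Let $\Z_{N,R}$ be the $C^1$ closure of this set.

\begin{lemma}\label{lem:null}
For each finite $k\ge2$ there is $N$ such that $\Z_{N,R}$ is null for every $R$.
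\end{lemma}
\begin{proof}
Take $\Lambda$ from Lemma~\ref{lem:four} and choose $N>4d(\Lambda+d+3)$. This is possible because $\Lambda$ depends only on $d$, $k$ and $\U_\eps$. In this proof, constants may also depend on $N$ and $R$.

By the min--max principle, $cn^{2/d}\le\lambda_n\le Cn^{2/d}$ uniformly on $\U_\eps$. Moreover, a change of the coefficients by $\delta$ in $C^0$ changes $\lambda_n$ by at most $C\delta n^{2/d}$. If we also move the atoms of $\nu$ by at most $\delta$, then $\D_h$ changes by at most
\[
C\delta+C\delta\sum_nn^{2/d}(1+chn^{1/d})^{-d-3}\le C\delta h^{-d-2}.
\]
The function $\D_h$ is also continuous in $r$, since each eigenvalue is continuous and the tails of the sums are uniformly small.

Take $h=h_j$ small and $\delta=h^{\Lambda+d+3}$. A bounded subset of $C^N(\overline B)$ has a $\delta$-net in $C^0$ with at most $\exp(C\delta^{-d/N})$ elements \cite{KT}, and these can be chosen from the subset itself. The set $\mathcal M_R$ contributes a further factor of at most $C\delta^{-R}$. Hence the pairs $(P,\nu)$ that occur in the definition of $\Z_{N,R}$ have a $\delta$-net $\mathcal N$ with
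\[
\#\mathcal N\le\exp(Ch^{-1/4}).
\]
Before taking the closure, each $r$ in $\Z_{N,R}$ satisfies $\min_{\mathcal N}\D_h\le Ch^{\Lambda+1}$. By continuity the same bound holds on the closure. Thus every $r\in\Z_{N,R}$ satisfies $\D_h(r;P,\nu)<h^\Lambda$ for some $(P,\nu)\in\mathcal N$.

Now let $j\ge j_0$, and condition on all coins in \eqref{eqn:random} except the $2M$ coins $\xi_{j,z_l}$ and $\xi_{j,z_l'}$. Then $r_\xi$ is uniformly distributed over a family of the form \eqref{eqn:words}. This family has $C^1$ diameter $O(h^k)$. If it meets $\Z_{N,R}$, then Lemma~\ref{lem:four} applies to every $(P,\nu)\in\mathcal N$.

A subset of an $n\times n$ grid that contains no rectangle has at most $2n^{3/2}$ elements \cite{KST}. Indeed, its row sizes $e_l$ satisfy $\sum e_l(e_l-1)\le n(n-1)$, and the Cauchy--Schwarz inequality gives the bound. With $n=2^M$, each element of $\mathcal N$ therefore accounts for conditional probability at most $2^{1-M/2}$. We conclude that
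\[
\mathbb P(r_\xi\in\Z_{N,R})\le\exp(Ch^{-1/4})\,2^{1-M/2}.
\]
Since $M=\lfloor h^{-1/3}\rfloor$, the right side tends to zero as $j\to\infty$.
\end{proof}

\begin{theorem}\label{thm:spec}
Let $d\ge2$ and $2\le k<\infty$. There is a negligible set $\Z\subset\mathcal R^k$ such that the following holds on $\Om=\Om_r$ for every $r\in\mathcal R^k\setminus\Z$. Let $g,\tilde g$ be smooth metrics that are simple on $\Om$, and let $V,\tilde V$ be smooth real potentials. If the Dirichlet operators $-\Delta_g+V$ and $-\Delta_{\tilde g}+\tilde V$ are almost isospectral, then
\[
\ds_g=\ds_{\tilde g}\quad\text{on }\partial\Om\times\partial\Om.
\]
If in addition $g$ and $\tilde g$ are conformal, then
\[
g=\tilde g\quad\text{and}\quad V=\tilde V\quad\text{in }\Om.
\]
For Gevrey coefficients, the same conclusions hold for all $r$ in a residual subset of $\mathcal R^\infty$.
\end{theorem}
\begin{proof}
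Let $B$ run through the balls of integer radius. For each $B$, the separated pairs of type (A), and those of type (B), form separable metric spaces in the $C^1\times C^2$ topology. They are therefore covered by countably many of the neighborhoods $\U_{\eps/2}$. This cover does not depend on $k$. For each neighborhood, choose $N$ by Lemma~\ref{lem:null}. Let $\Z$ be the part in $\mathcal R^k$ of the union of the sets $\Z_{N,R}$, over all these neighborhoods and all $R$. Then $\Z$ is negligible.

Suppose that one of the conclusions fails on $\Om_r$. By Lemma~\ref{lem:rigid}(i), either the boundary distance functions differ, or $g=\tilde g$ and $V\not\equiv\tilde V$. Lemma~\ref{lem:sep} gives a separated pair $(r,P)$ whose operators are almost isospectral. It lies in one of the chosen neighborhoods. Since $P$ is smooth, $\|P\|_{C^N}\le R$ and $\nu\in\mathcal M_R$ for some $R$. Hence $r\in\Z$.

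For the last assertion, define $\Z'_R$ like $\Z_{N,R}$, but replace the $C^N$ bound by
\[
\sup|\partial^\kappa P|\le R^{|\kappa|+1}(|\kappa|!)^R\quad\text{for all multi-indices }\kappa.
\]
For every $N$, the set $\Z_R'$ lies in some $\Z_{N,R'}$. So it is null for every finite $k$. Its complement is thus $C^1$-open and dense in every $\mathcal R^k$. By approximation with smooth functions, the complement is open and dense in $\mathcal R^\infty$. The preceding argument shows that every $r$ at which the conclusions fail for Gevrey coefficients lies in one of these countably many sets.
\end{proof}

\begin{remark}
Pestov and Uhlmann \cite{PU} proved that a simple surface is determined by its boundary distance function, up to a diffeomorphism fixing the boundary. Hence, on a residual set of smooth star-shaped planar domains, any two isospectral simple Gevrey metrics are isometric. No conformality assumption is needed for this.
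\end{remark}

\subsection{Determination of the model from one sensor}
We can now answer the question posed in the Introduction.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$, and let $\Om=\Om_r$ with $r\in\mathcal R^k\setminus\Z$ as in Theorem~\ref{thm:spec}. Let $x_0\in\Om$, and let $\mathcal T\subset(0,T]$ have a positive accumulation point. Suppose that two sets of data satisfy Assumption~\ref{ass:data}, that both are visible at $x_0$, and that
\[
U(x_0,t)=\tilde U(x_0,t)\quad\text{for all }t\in\mathcal T.
\]
Then
\[
\al=\tilde\al,\qquad a=\tilde a,\qquad q=\tilde q,\qquad v-w=\tilde v-\tilde w.
\]
In particular, $v=\tilde v$ if the two problems have the same source and boundary data. If $d=2$ and $a=\tilde a$ is given, then only the first set of data needs to be visible. For Gevrey coefficients, all conclusions hold for $r$ in a residual subset of $\mathcal R^\infty$.
\end{theorem}
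\begin{proof}
By Lemma~\ref{lem:trace}, $\al=\tilde\al$ and every $\lambda_n$ is an eigenvalue of $\tilde A$. If both sets of data are visible, the converse inclusion also holds and all eigenvalues are simple. So the operators are isospectral.

Suppose instead that $d=2$ and $a=\tilde a$. Let $e_1,e_2,\dots$ be the eigenvalues of $\tilde A$ that remain after one copy of each $\lambda_n$ is removed. Since $|\lambda_n-\tilde\lambda_n|\le\|q-\tilde q\|_{L^\infty}$ and $\Tr e^{-tA}\le C/t$, we have
\[
\sum_le^{-te_l}=\Tr e^{-t\tilde A}-\Tr e^{-tA}\le\big(e^{t\|q-\tilde q\|_{L^\infty}}-1\big)\Tr e^{-tA}\le C,\qquad0<t\le1.
\]
Letting $t\to0$ shows that there are finitely many $e_l$. So the operators are almost isospectral.

In both cases, Theorem~\ref{thm:spec} and \eqref{eqn:liou} give $a=\tilde a$ and $q=\tilde q$. The two operators then have the same simple eigenpairs, and Lemma~\ref{lem:trace} gives $c_n=\tilde c_n$. Since $\fy_n(x_0)\ne0$ for all $n$, we obtain $v-w=\tilde v-\tilde w$. Equal source and boundary data imply $w=\tilde w$.
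\end{proof}

\begin{remark}
Visibility is a generic condition. For fixed $a$, the potentials with simple spectrum form a residual set, by the argument of Albert \cite{Albert}. Indeed, a multiple eigenvalue with orthonormal eigenfunctions $\fy,\fy'$ is split by any perturbation $0\le p\in C_c^\infty(\Om)$ with $(p\fy,\fy')\ne0$. Such a $p$ exists because nodal sets have measure zero. For the same reason, almost every $x_0$ lies on no nodal set. Then $v$ only has to avoid countably many closed hyperplanes in $L^2(\Om)$.

The conditions on the spectrum and on $x_0$ are also necessary. If one of them fails, some eigenfunction vanishes at $x_0$, and it can be added to $v$ without changing \eqref{eqn:obs}.
\end{remark}

\begin{remark}
Some domains must be excluded. Suppose that two different operators have the same simple spectrum and that none of their eigenfunctions vanishes at $x_0$. Take $f=b=0$ and nonzero numbers $\kappa_n$ that decay fast enough. Then
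\[
v=\sum_n\kappa_n\tilde\fy_n(x_0)\fy_n\qquad\text{and}\qquad\tilde v=\sum_n\kappa_n\fy_n(x_0)\tilde\fy_n
\]
give visible data with the same observation. On a domain with a nontrivial Euclidean symmetry $\iota$, such pairs are provided by $a\equiv1$ and the potentials $q$ and $q\circ\iota$, with $q$ generic. Thus Theorem~\ref{thm:main} fails on a square and on a ball.
\end{remark}

\begin{remark}
In the plane, Theorem~\ref{thm:spec} needs the coefficients to be smoother than the boundary. Let $\Om$ be any $C^\infty$ planar domain with positively curved boundary. Let $\Psi$ be a conformal automorphism of $\Om$ with a boundary fixed point at which $|\Psi'|\ne1$. By the Kellogg--Warschawski theorem, $\Psi$ is a smooth diffeomorphism of $\overline\Om$. The metrics ${\rm d}x^2$ and $|\Psi'|^2{\rm d}x^2$ are then smooth, simple, conformal and isometric, but different. So in the last assertion of Theorem~\ref{thm:spec}, ``Gevrey'' cannot be replaced by ``smooth''.
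\end{remark}

\section{Conclusion}
On almost every star-shaped $C^k$ domain, one Dirichlet spectrum determines a smooth diffusivity with simple metric together with a smooth potential. As a result, one passive point sensor determines these coefficients, the fractional order and the initial condition among visible states. The result concerns uniqueness only, and we give no stability rate or reconstruction algorithm. It does not cover polyhedral domains or the merely bounded potentials treated in \cite{WYZ}. We also leave open whether simplicity can be dropped, and whether the visibility of the second set of data can be dropped when $d=3$ or when $a$ is unknown.

\section*{Appendix}
\noindent\textbf{A. Proof of Lemma~\ref{lem:lower}}
\begin{proof}
Put $\Om=\Om_r$ and $u(\cdot,s)=p_s^\Om(x,\cdot)$. This is a positive solution of $\partial_su=\Delta_gu$ in $\Om$. We use the local estimate of Li and Yau \cite[Theorem 1.2]{LY}. At a point whose $g$-distance from $\partial\Om$ is at least $2R$, with $R\le1$, and for $1<\kappa\le2$, it gives
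\[
|\nabla\log u|_g^2-\kappa\,\partial_s\log u\le\frac C{(\kappa-1)R^2}+\frac Cs.
\]
The constant depends only on $d$ and a lower bound for the Ricci curvature. Completing the square, we find that along a path $x(s)$,
\begin{equation}\label{eqn:LY}
\frac{\rm d}{{\rm d}s}\log u(x(s),s)\ge-\frac\kappa4|\dot x|_g^2-\frac C{(\kappa-1)R^2}-\frac Cs.
\end{equation}

Let $s_*=c\rho^2$. If $c$ is small, \eqref{eqn:exit} shows that the diffusion started at $x$ stays in $\Om$ up to time $s_*/2$ with probability at least $\frac12$. By the Cauchy--Schwarz inequality,
\[
u(x,s_*)=\int_\Om p^\Om_{s_*/2}(x,\cdot)^2\d\!\vol_g\ge\frac1{4\vol_g(\Om)}\ge c.
\]

From time $s_*$ on, we follow a minimizing geodesic from $x$ to $x'$, of length $L$. By Lemma~\ref{lem:geom}(ii), at arc length $\ell$ we may take $R=c(\rho+\min(\ell,L-\ell))$. For a parameter $\mathsf v\ge0$, choose
\[
|\dot x|_g=\mathsf v+\frac1R,\qquad\kappa=1+\frac1{1+\mathsf vR}.
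\]
The travel time $\int_0^L(\mathsf v+1/R)^{-1}\d\ell$ is continuous in $\mathsf v$. It is at least a fixed positive constant for $\mathsf v=0$, and it is at most $L/\mathsf v$. For small $t$, it therefore equals $t/2-s_*$ for some $\mathsf v\le L/(t/2-s_*)$.

With these choices,
\[
\frac1{|\dot x|_g}\Big(\frac\kappa4|\dot x|_g^2+\frac C{(\kappa-1)R^2}\Big)\le\frac{\mathsf v}4+\frac CR.
\]
Both $\int_0^L{\rm d}\ell/R$ and $\int_{s_*}^{t/2}{\rm d}s/s$ are at most $C\log(1/\rho)$. Since $s_*\le t^2$, we also have $\mathsf vL/4\le L^2/2t+C$. Integrating \eqref{eqn:LY} gives
\[
\log u(x',t/2)\ge-\frac{L^2}{2t}-C\log\frac1\rho,
\]
as claimed.
\end{proof}

\noindent\textbf{B. Proof of Lemma~\ref{lem:speed}}
\begin{proof}
For $\Re z>0$, we have $\int_\R e^{-zs^2}\cos(s\sqrt\lambda)\d s=\sqrt{\pi/z}\,e^{-\lambda/4z}$. Define the holomorphic function
\[
H(z)=\sqrt{\pi/z}\int e^{-\lambda/4z}\d\mu(\lambda).
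\]
If $\Re z\ge1$, then $\Re(1/z)\ge|z|^{-2}$. Hence, for some integer $n$, the integral converges absolutely with a bound $C|z|^n$ in this half plane. Increasing $n$ if necessary, the hypothesis gives $|H(z)|\le Cz^ne^{-4L^2z}$ for real $z\ge1$.

The function $z^{-n}e^{4L^2z}H(z)$ is thus of exponential type, and it is bounded on the line $\Re z=1$ and on the ray $[1,\infty)$. The Phragm\'en--Lindel\"of principle, applied in the two quadrants, yields
\[
|H(z)|\le C|z|^ne^{-4L^2\Re z},\qquad\Re z\ge1.
\]

Let $\tau_1<4L^2$ be the maximum of the support of $\psi$, and put $\Psi(z)=\int\psi(\tau)e^{z\tau}\d\tau$. Then $|\Psi(z)|\le C|z|^{-n-2}e^{\tau_1\Re z}$ for $\Re z\ge1$. By Fourier inversion, for any $x\ge1$,
\[
\psi(s^2)=\frac1{2\pi{\rm i}}\int_{\Re z=x}\Psi(z)e^{-zs^2}\d z.
\]
By Fubini's theorem, the integral in the lemma equals
\[
\frac1{2\pi{\rm i}}\int_{\Re z=x}\Psi(z)H(z)\d z=O\big(e^{-(4L^2-\tau_1)x}\big).
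\]
Letting $x\to\infty$ completes the proof.
\end{proof}

\end{document}
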